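# The vanishing sector of the Fortuin-Kasteleyn Ising model on high-dimensional tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simulations by Fang, Zhou and Deng suggest that the critical Fortuin-Kasteleyn (FK) Ising model on a torus of volume $V=L^d$ has a rare sector of configurations without a giant cluster, whose scaling changes at $d=6$. We prove this, up to logarithms, for the nearest-neighbor model in every dimension $d\ge5$. Let $s_*=\max(L^{1+d/2},L^{2d/3})$. The probability that no cluster exceeds size $s$ is of order $s/V^{3/4}$ for all $s$ between a multiple of $s_*\ln V$ and $V^{3/4}$. It becomes negligible a polylogarithmic factor below $s_*$. The sector therefore vanishes with exponent $1/20$ for $d=5$ and $1/12$ for $d\ge6$. For $d\ge7$ it makes the mean size of the second-largest cluster $V^{7/12}$ up to logarithms, which corrects the conjectured exponent. We also obtain the law of the largest cluster between the two scaling windows.

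## I. Introduction

The Ising model on the torus $\mathbb T=(\mathbb Z/L\mathbb Z)^d$ has weight $\exp(K\sum_{\langle xy\rangle}\sigma_x\sigma_y)$. Its FK representation gives a bond configuration $\omega$ with $k(\omega)$ clusters the weight $(e^{2K}-1)^{|\omega|}2^{k(\omega)}$. Independent fair signs on the clusters reproduce the spins. We write $\mathcal C_1\ge\mathcal C_2\ge\cdots$ for the cluster sizes, $M=\sum_x\sigma_x$ for the magnetization, and $t=K_c-K$, where $K_c$ is the critical coupling of $\mathbb Z^d$.

Chayes, Coniglio, Machta and Shtengel [2] predicted that six is the upper critical dimension of the clusters. Fang, Zhou and Deng [1] studied the consequences on tori numerically. They conjectured two configuration sectors, two length scales and two scaling windows, with exponents that change at $d=6$. Their picture builds on rigorous [3] and numerical [4] work on the complete graph, and the loop representation later gave it a heuristic explanation [5].

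On $\mathbb Z^d$, van Engelenburg, Garban, Panis and Severo [6] established the role of $d=6$ through one-arm and volume exponents. On the torus, Liu, Panis and Slade [7] determined the order of the susceptibility at $t={\rm const}\cdot V^{-1/2}$. These results do not control the rare event that the giant cluster is missing at $K_c$. That event is our subject.

Throughout, $d\ge5$, $L$ is even and large, and
$$\ell=\ln V,\qquad s_*=\max(L^{1+d/2},L^{2d/3}).$$
The constants $c$ (small), $A$ (large), and those implied by $\lesssim$ and $\asymp$ depend only on $d$. "With high probability" (w.h.p.) means with probability $1-O(V^{-10})$.

*Two configuration sectors.* The main result describes the lower tail of the largest cluster.

**Theorem 1.** At $K=K_c$,
$$\mathbb P(\mathcal C_1\le s)\asymp \frac{s}{V^{3/4}}\qquad\text{for } As_*\ell\le s\le V^{3/4},$$
whereas $\mathcal C_1\ge s_*\ell^{-52}$ w.h.p. Conditionally on the sector $\mathcal S=\{\mathcal C_1\le As_*\ell\}$, also $\mathcal C_2\ge s_*\ell^{-52}$ with probability tending to one.

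Thus $\mathbb P(\mathcal S)\asymp \ell\,V^{-\theta}$, with the following exponents.

| $d$ | $s_*$ | $\theta$, proved | $\theta$, estimated in [1] |
|---|---|---|---|
| 5 | $L^{7/2}$ | $1/20$ | $0.046(4)$ |
| 6 | $L^4$ | $1/12$ | $0.088(3)$ |
| $\ge7$ | $V^{2/3}$ | $1/12$ | $0.087(9)$ for $d=7$ |

*Two length scales.* A single cluster carries the magnetization, down to the scale of the sector.

**Theorem 2.** (a) For $K\in[K_c/2,K_c]$, w.h.p.,
$$\sum_{i\ge2}\mathcal C_i^2\lesssim s_*^2\ell^{3/2},\qquad \big||M|-\mathcal C_1\big|\lesssim s_*\ell .$$
(b) At $K_c$, $\mathbb E\,\mathcal C_2\gtrsim s_*^2V^{-3/4}\ell^{-51}$. For $d\ge7$,
$$V^{7/12}\ell^{-51}\lesssim\mathbb E\,\mathcal C_2\lesssim V^{7/12}\ell^2.$$

Reference [1] conjectures $\mathbb E\,\mathcal C_2\sim L^{1+d/2}/\ln L$. That exponent is therefore incorrect for every $d\ge7$ other than $12$. For $d=7$ the true value is $49/12$ rather than $9/2$.

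*Two scaling windows.* Let $\chi$ be the torus susceptibility. Put $m=\sqrt{V\chi}$ and $t_*=\min(L^{-2},L^{-d/3})$.

**Theorem 3.** Let $K\in[K_c/2,K_c]$.

(a) $\mathbb P(\mathcal C_1\le s)\asymp s/m$ for $As_*\ell\le s\le m$.

(b) Suppose $V^{-1/2}\ll t\ll t_*\ell^{-2}$. Then $\mathbb P(\mathcal C_1\le s)/\mathbb P(m|Z|\le s)\to1$ uniformly for $s\gg s_*\ell$, where $Z$ is standard normal.

(c) If $t\asymp t_*$, then w.h.p. $s_*\ell^{-52}\le\mathcal C_2\le\mathcal C_1\lesssim s_*\ell^{1/2}$.

The proof has two main steps. First, exploring clusters drives the unexplored system away from criticality while leaving it ferromagnetic. A Lee-Yang inequality then shows that the law of $M$ has no structure on scales between $L^3$ and $V^{3/4}$. Second, deleting a large cluster makes the remainder strongly subcritical, so $|M|$ and $\mathcal C_1$ agree.

Combining an exploration martingale with capacity estimates is familiar from the metric-graph free field [8]. Li, Mei and Xia [9] recently used an FK exploration together with the GHS inequality to prove a three-point bound.

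Section II collects the tools. Section III proves Theorems 1 and 2, Sec. IV proves Theorem 3, and Sec. V lists what remains open.

## II. Observables and tools

### A. Notation and known results

Always $K\in[K_c/2,K_c]$. For ferromagnetic couplings $J$ in zero field, set
$$\tau(x,y)=\langle\sigma_x\sigma_y\rangle,\qquad \chi(x)=\sum_y\tau(x,y),\qquad \chi^*=\sup_x\chi(x).$$
For periodic couplings, $\bar\chi$ is the average of $\chi(x)$ over a period. For $\Lambda\subset\mathbb T$, let $v(\Lambda)$ be the variance of the total spin in the free model on $\Lambda$. Thus $v(\mathbb T)=m^2$. Put $g(x)=\max(1,|x|_\infty)^{2-d}$, using the torus distance on $\mathbb T$. Clusters are denoted by $\Gamma$, and $f(\Gamma)=\sum_{x\in\Gamma}f(x)$.

We freely use the Griffiths, FKG and Lebowitz inequalities, the switching lemma and the domain Markov property [10,11]. We also use the following results.

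1. On $\mathbb Z^d$ we have $\chi\asymp1/t$ [11] and [12]
$$\tau(0,x)\lesssim g(x)e^{-c\sqrt t|x|},\qquad \tau(0,x)\gtrsim g(x)\ \text{ for }|x|\le c/\sqrt t. \tag{1}$$
Consequently $\sum_n\tau(0,x+Ln)\lesssim g(x)+(tV)^{-1}$ for $x\in\mathbb T$.
2. On $\mathbb Z^d$ at $K_c$, in a uniform field $h>0$, $\langle\sigma_0\rangle_h\lesssim h^{1/3}$ [13].
3. On $\mathbb T$ at $K_c$, $\chi\gtrsim V^{1/2}$ [7].
4. *Gaussian domination* [14]. If $\sum_xf(x)=0$ on $\mathbb T$, then
$$\ln\langle e^{\sum f\sigma}\rangle\le\frac1{2KV}\sum_{p\ne0}\frac{|\hat f(p)|^2}{\epsilon(p)},\qquad \epsilon(p)=2\sum_j(1-\cos p_j).$$
5. *Tree bound* [11]. On any graph, the fourth Ursell function satisfies $0\le-U_4(x_1,\dots,x_4)\le2\sum_w\prod_i\tau(x_i,w)$.
6. Take a double random current with sources $\{z,y\}$ and $\emptyset$. The cluster of $z$ contains $w$ with probability $\tau(z,w)\tau(w,y)/\tau(z,y)$. It contains both $w$ and $w'$ with probability at most
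$$\frac{\tau(z,w)\tau(w,w')\tau(w',y)+\tau(z,w')\tau(w',w)\tau(w,y)}{\tau(z,y)}.$$
This is Proposition A.3 of [15], whose proof applies to any finite ferromagnet.
7. *GHS inequality* [16]. In a field $h\ge0$, $0\le\langle\sigma_x;\sigma_y\rangle_h\le\tau(x,y)$. Hence in zero field $\langle e^{zX}\rangle\le e^{z^2{\rm Var}(X)/2}$ for $X=\sum f\sigma$ with $f\ge0$.

Our calculations on $\mathbb Z^d$ have $K<K_c$. All sums then converge exponentially, so finite-volume relations pass to the limit.

Suppose $X=\sum f\sigma$ satisfies $\langle e^{zX}\rangle\le e^{z^2v/2}$ for real $z$. Then
$$\mathbb P(|X|\ge u)\le2e^{-u^2/2v},\qquad \mathbb P\Big(\sum_\Gamma f(\Gamma)^2\ge4u^2\Big)\le11e^{-u^2/2v}. \tag{2}$$
For the second bound, condition on the clusters. The Paley-Zygmund inequality gives $X^2\ge\frac14\sum_\Gamma f(\Gamma)^2$ with probability at least $3/16$.

### B. Comparison inequalities

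Part (a) below is a form of the Simon-Lieb inequality [17]. Part (b) adapts the unfolding argument of [7] to general couplings and a field.

**Lemma 1.** (a) If $0\le J'\le J$, then, summing over oriented edges,
$$\tau_J(x,y)\le\tau_{J'}(x,y)+\sum_{(a,b)}\tau_{J'}(x,a)(J-J')_{ab}\,\tau_J(b,y).$$
(b) Lift couplings on $\mathbb T$ periodically to $\mathbb Z^d$. Then $\tau^{\mathbb T}(x,y)\le\sum_n\tau^{\mathbb Z^d}(x,y+Ln)$. In a uniform field $h\ge0$, also $\langle\sigma_x\rangle^{\mathbb T}_h\le\langle\sigma_x\rangle^{\mathbb Z^d}_h$.

*Proof.* (a) Split each edge into a $J'$ edge and an extra edge of strength $J-J'$. By switching, $\tau_J-\tau_{J'}$ is the normalized weight of pairs of currents with two properties:

- a $J$-current has sources $\{x,y\}$ and a $J'$-current is sourceless;
- their sum does not join $x$ to $y$ through $J'$ edges.

Some extra edge $(a,b)$ leaving the $J'$-cluster of $x$ then carries positive current. Remove one unit from it, which costs at most a factor $(J-J')_{ab}$, and switch the sources $\{x,a\}$.

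(b) Take a current $n$ on $\mathbb T$ and a current $\tilde n$ on a large box of $\mathbb Z^d$. Represent the field by a ghost vertex. Let the target be $y$ in the first claim and the ghost in the second.

Grow a tree from $x$, giving each reached vertex $u$ a lift $\tilde u$. To test an edge $uw$ with $w$ unreached, reveal $n(uw)+\tilde n(\tilde u\tilde w)$, where $\tilde u\tilde w$ is the lift at $\tilde u$. If the sum is positive, add $w$ with lift $\tilde w$. No edge is tested twice.

If the sources of $n$ are $x$ and the target, the tree reaches the target along a path determined by the revealed sums. For a fixed positive sum, the splittings with $n(uw)$ even and with $n(uw)$ odd have equal total weight. Reversing these parities along the path therefore moves the sources from $n$ to $\tilde n$ without changing the weight. Dividing by the partition functions proves both claims. ∎

Part (b) and result 2 give
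$$\langle e^{zM}\rangle\le e^{AV|z|^{4/3}},\qquad m\lesssim V^{3/4}. \tag{3}$$
The Lebowitz inequality gives $d\chi/dK\le2d\chi^2$. Together with results 1 and 3, we obtain on $\mathbb T$
$$\chi\asymp(t+V^{-1/2})^{-1},\qquad \tau(0,x)\lesssim g(x)+(tV)^{-1}. \tag{4}$$
Part (a) gives, with $\chi^*$ computed in $\Lambda$,
$$0\le v(\Lambda)-v(\Lambda\setminus U)\lesssim|U|\,\chi^{*2}. \tag{5}$$

**Lemma 2.** For couplings $J\le K_c$ on $\mathbb T$, or $L$-periodic couplings $J\le K<K_c$ on $\mathbb Z^d$, we have $\chi^*\lesssim L^2+\bar\chi$.

*Proof.* Apply Lemma 1(a) with $J'=\min(J,K_c-L^{-2})$. The periodized function $\tau_{J'}$ is $O(g)$. Splitting the sum at distance $\varepsilon L$ gives
$$\chi(x)\lesssim L^2+L^{-2}\sum_{z\in\mathbb T}g(x-z)\chi(z)\lesssim L^2+\varepsilon^2\chi^*+\varepsilon^{2-d}\bar\chi .$$
Choose $\varepsilon$ small and absorb the middle term. ∎

### C. Exploring clusters

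Let $\Gamma'$ be the reached part of the current cluster, and $\Lambda$ the set of unreached vertices. We test edges from $\Gamma'$ to $\Lambda$ one at a time. When none remains, the cluster is finished and a new one may be started.

Condition on the revealed edges and on the spin of $\Gamma'$, say $+1$. The spins in $\Lambda$ then form an Ising model in a field $h\ge0$, produced by the untested edges to $\Gamma'$. Moreover, $\langle\sigma_x\rangle_h$ is the conditional probability that $x$ joins the cluster. Put
$$N=\sum_{x\in\Lambda}\langle\sigma_x\rangle_h,\qquad Y=|\Gamma'|+N .$$
Then $Y$ is the conditional mean of the final cluster size, and so is a martingale.

The two outcomes of testing an edge to $w$ give values of $Y$ that differ by $\sum_x\langle\sigma_x;\sigma_w\rangle/(1+\langle\sigma_w\rangle)$. Here the expectations are taken with that edge closed. By GHS, the increments of $Y$ are thus at most $\chi^*$. Reaching $n$ vertices takes at most $2dn$ tests, so Azuma's inequality gives, in any subgraph,
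$$\mathbb P(|\Gamma_x|\ge n)\le e^{-cn/\chi^{*2}}\qquad(n\ge2\chi^*). \tag{6}$$

## III. Results at criticality

The estimates in Secs. III A and III B hold uniformly for $K\in[K_c/2,K_c]$.

### A. The probability distribution of the magnetization

**Lemma 3.** For a finite ferromagnet in a field $h\ge0$, let $F(z)=\langle e^{zM}\rangle_h$. For $0<y<1$, define $y_1,y_2$ by $\sinh y_1=\sin y$ and $\sinh y_2=2\sin y$. Then
$$|F(iy)|\le F(y_1)^3/F(y_2).$$

*Proof.* By the Lee-Yang theorem [18], $F(z)=\prod_j(e^z-\zeta_je^{-z})/(1-\zeta_j)$. The $\zeta_j$ lie in the closed unit disc and are symmetric under conjugation.

For ${\rm Re}\,z\ge0$, the function $\zeta\mapsto\ln|e^{2z}-\zeta|$ is the Poisson integral of its values on the unit circle. Pairing $e^{i\vartheta}$ with $e^{-i\vartheta}$, we obtain a positive measure $\nu$ such that
$$\ln|F(z)|=\int\ln\Big|1+\frac{\sinh^2z}{\sin^2(\vartheta/2)}\Big|\,\nu(d\vartheta).$$
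Now apply the inequality $|1-q|(1+4q)\le(1+q)^3$, valid for $q\ge0$, with $q=\sin^2y/\sin^2(\vartheta/2)$. ∎

In zero field, $F(z)=\prod_j(1+z^2/\alpha_j^2)$ with real $\alpha_j$ [19]. If $v$ is the variance of $M$ and $u_4$ its fourth cumulant, then
$$\sum_j\alpha_j^{-2}=\frac v2,\qquad\sum_j\alpha_j^{-4}=\frac{|u_4|}{12},\qquad |u_4|\le2\chi^{*3}v. \tag{7}$$
The last inequality is the tree bound.

**Proposition 4.** On $\mathbb T$, $|\langle e^{iyM}\rangle|\lesssim\exp(-c|my|^{4/3})$ for $|y|\le y_0:=cL^{-3}$.

*Proof.* Let $y>0$ and $\chi_y=\kappa y^{-2/3}$, with $\kappa$ a small constant. Take $y_0=\kappa^{3/2}L^{-3}$, so that $\chi_y\ge L^2$. Explore until $v:=v(\Lambda)\le V\chi_y$.

If $m^2\le V\chi_y$, we stop immediately, with $v=m^2$ and $N=0$. Otherwise, by (3), (5) and Lemma 2, each step lowers $v$ by a fraction $O(V^{-1/2})$ at most. We therefore stop with $v\ge V\chi_y/2$. In both cases Lemma 2 and (7) give $y^4|u_4|\lesssim\kappa^3y^2v$ for the zero-field model on $\Lambda$.

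Let $F$ be the generating function of the total spin in $\Lambda$, in the field $h$ created by the exploration. For $z\ge0$,
$$\frac{vz^2}2-\frac{|u_4|z^4}{24}\le\ln F(z)\le Nz+\frac{vz^2}{2}.$$
The upper bound is GHS. For the lower bound, Griffiths' inequality shows that removing $h$ decreases $F(z)$, and then (7) applies.

Since $y_1\le y$ and $y_2=2y(1+O(y^2))$, Lemma 3 gives, for small $\kappa$,
$$|F(iy)|\le\exp(3Ny-vy^2/4).$$
If $N\le vy/24$, this is at most $e^{-vy^2/8}$.

It remains to bound the probability that $N$ is larger. The variable $N$ is at most the conditional mean of $\mathcal C_1$, so for $z>0$
$$\mathbb Ee^{zN}\le2\,\mathbb E\cosh(z\mathcal C_1)\le2\,\mathbb E\prod_\Gamma\cosh(z|\Gamma|)=2\langle e^{zM}\rangle .$$
If any exploration took place, then $vy\gtrsim Vy^{1/3}$. Taking $z$ to be a small multiple of $y$ in (3) gives $\mathbb P(N>vy/24)\le2e^{-cVy^{4/3}}$. Hence
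$$|\langle e^{iyM}\rangle|\le\mathbb E|F(iy)|\le3\exp[-c\min(m^2y^2,Vy^{4/3})].$$
The bound $m^{4/3}\lesssim V$ finishes the proof. ∎

**Proposition 5.** $\mathbb P(|M|\le s)\asymp s/m$ for $AL^3\le s\le m$.

*Proof.* Define
$$\rho(x)=\frac1{2\pi}\int_{|y|\le y_0}e^{-ixy}\langle e^{iyM}\rangle\,dy.$$
Proposition 4 gives $|\rho|\lesssim1/m$.

The indicator of an interval $I$ has a majorant and a minorant with Fourier support in $[-y_0,y_0]$ and $L^1$ error $O(1/y_0)$ [20]. For each such function $\psi$, we have $\mathbb E\psi(M)=\int\psi\rho$. Therefore
$$\mathbb P(M\in I)=\int_I\rho+O(L^3/m). \tag{8}$$
This proves the upper bound.

Suppose $tV^{1/2}\to\infty$ and $m/L^3\to\infty$. By (4) and (7), $|u_4|/m^4\le2\chi^2/V\to0$. The product formula then gives $\langle e^{iuM/m}\rangle\to e^{-u^2/2}$. Proposition 4 justifies dominated convergence, so
$$\sup_x\big|m\rho(mx)-(2\pi)^{-1/2}e^{-x^2/2}\big|\to0. \tag{9}$$
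Together with (8), this proves the lower bound for $t\ge t_0:=A_0V^{-1/2}$, with $A_0$ a large constant.

Now let $t<t_0$, and put $E=\{|M|\le s\}$. Write $\mathcal Z_K$ for the spin partition function. The Cauchy-Schwarz inequality gives
$$\mathbb P_K(E)\ge\frac{\mathcal Z_{K-t_0}^2}{\mathcal Z_K\mathcal Z_{K-2t_0}}\;\frac{\mathbb P_{K-t_0}(E)^2}{\mathbb P_{K-2t_0}(E)}. \tag{10}$$
By the Lebowitz inequality, Gaussian domination and (3),
$$\partial_K^2\ln\mathcal Z_K\lesssim V\sum_x\tau(0,x)^2\lesssim\chi^2+\sum_{p\ne0}\epsilon(p)^{-2}\lesssim V.$$
The first factor in (10) is thus bounded below. At all three couplings $m\asymp V^{3/4}$, so the bounds already proved make the second factor $\gtrsim s/V^{3/4}$. Monotonicity in $s$ covers the constant ratios between the three values of $m$. ∎

### B. The cost of removing clusters

Call a finite set $S$ *sparse* if $\sum_{u'\in S\setminus\{u\}}g(u-u')\le\delta$ for every $u\in S$. The small constant $\delta$ is chosen last. For $u\in S$ and $z=u\pm Re_1$,
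$$\sum_{u'\in S}g(z-u')\le R^{2-d}+(1+R)^{d-2}\delta. \tag{11}$$
Let $J_\lambda$, for $\lambda\in[1/2,1]$, equal $\lambda K$ on the edges $e(u)=\{u,u+e_1\}$ with $u\in S$, and $K$ elsewhere.

**Lemma 6.** Let $U$ be finite and $\mu:U\to[0,1]$. Suppose $\sum_{y\in U}g(x-y)\mu(y)\le Q$ for all $x\in U$, where $Q\ge1$. Then $U$ contains a sparse set with $|S|\ge\delta\mu(U)/4Q$.

*Proof.* Select each $y$ independently with probability $\delta\mu(y)/2Q$. Discard the selected points at which the sum of $g$ over the other selected points exceeds $\delta$. By Markov's inequality, each selected point survives with probability at least $1/2$. ∎

In the next lemma the graph is either $\mathbb Z^d$ with $t>0$, or $\mathbb T$ with $t\ge V^{-1/3}$. In both cases $\tau\lesssim g+\varepsilon_L$, where $\varepsilon_L=0$ on $\mathbb Z^d$ and $\varepsilon_L=V^{-2/3}$ on $\mathbb T$.

**Lemma 7.** Fix $\eta>0$ and then a sufficiently large $R$. Suppose all couplings lie in $[K/2,K]$ and $\chi(u\pm Re_1)\ge\eta\chi^*$. Then
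$$\sum_{x,y}\frac{\partial\tau(x,y)}{\partial J_{e(u)}}\ge c(\eta,R)\,\chi^{*2}.$$

*Proof.* Put $a=u-(R-r)e_1$ and $b=u+(R-r)e_1$, with $r$ to be chosen. Let $I$ be the set of vertices strictly between $a$ and $b$. A superscript $\circ$ denotes the model with $I$ deleted.

For $z=u-Re_1$, Lemma 1(a) gives
$$\chi(z)-\chi^\circ(z)\lesssim(r^{3-d}+R\varepsilon_L)\chi^*.$$
Choose $r$, depending on $\eta$ but not on $R$, so that $\chi^\circ(z)\ge\eta\chi^*/2$. Griffiths' inequality gives
$$\chi^\circ(a)\ge\tau^\circ(a,z)\chi^\circ(z)\ge\eta'\chi^*,\qquad \eta'=\tfrac\eta2\tanh^r(K_c/4).$$
The same holds at $b$. Also $\sum_w\tau(a,w)\tau(w,b)\lesssim(R-r)^{4-d}+o(1)$ as $L\to\infty$. For large $R$, the tree bound therefore yields
$$\sum_{x,y\notin I}\langle\sigma_x\sigma_y;\sigma_a\sigma_b\rangle^\circ\ge2\chi^\circ(a)\chi^\circ(b)-2\chi^{*2}\sum_w\tau(a,w)\tau(w,b)\ge\eta'^2\chi^{*2}. \tag{12}$$

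We now return to the original graph, with $e=e(u)$. In the FK model,
$$\frac{\partial\tau(x,y)}{\partial J_e}=\frac{2\,{\rm Cov}(\mathbf 1_{x\leftrightarrow y},\omega_e)}{1-e^{-2J_e}}.$$
Condition on all edges meeting $I$ other than $e$. The conditional covariances are nonnegative by FKG. The two conditional means are increasing in the conditioning, so their covariance is nonnegative too. We may therefore keep a single conditioning configuration.

Keep the one in which the edges along the segment from $a$ to $b$ are open and the side edges are closed. Its probability is at least $c(R)$. Under this conditioning, $e$ acts as an edge between $a$ and $b$ added to the $\circ$ model. For $x,y\notin I$, the derivative with respect to its coupling is
$$\frac{1-\tanh^2J_e}{(1+\tau^\circ(a,b)\tanh J_e)^2}\,\langle\sigma_x\sigma_y;\sigma_a\sigma_b\rangle^\circ .$$
Sum over $x,y\notin I$ and use (12). The remaining terms are nonnegative. ∎

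**Proposition 8.** Let $U\subset\mathbb T$, $\mu$ and $Q$ be as in Lemma 6. Then
$$v(\mathbb T\setminus U)\lesssim L^{d+2}+V^2Q/\mu(U).$$

*Proof.* By monotonicity and continuity in $K$, we may assume $0<t\le cL^{-2}$. Take $S$ from Lemma 6 and lift $J_\lambda$ to $\mathbb Z^d$. Griffiths' inequality and Lemma 1(b) give $v(\mathbb T\setminus U)\le V\bar\chi_{1/2}$. We may assume $\bar\chi_{1/2}\ge L^2$. Then $\chi^*_\lambda\asymp\bar\chi_\lambda$ for all $\lambda\in[1/2,1]$, by Lemma 2.

We claim that there are constants $\eta,\delta_0>0$ such that, for the couplings $J_\lambda$,
$$\sum_{u\in S}g(z-u)\le\delta_0\quad\Longrightarrow\quad\chi(z)\ge\eta\chi^*, \tag{13}$$
where the sum uses the torus distance.

Put $B=z+[-L,L]^d$ and $X=\sum_{w\in B}\tau(z,w)\chi(w)$. Choose $y$ with probability $\tau(z,y)/\chi(z)$, and sample the double current of result 6. Let $n$ count the vertices of $B$ in the cluster of $z$. Then
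$$\mathbb En=X/\chi(z),\qquad \mathbb En^2\lesssim L^4\chi^*/\chi(z).$$
Since $(\mathbb En)^2\le\mathbb En^2$, we get $\chi(z)\gtrsim X^2/(L^4\chi^*)$. It remains to show $X\gtrsim L^2\chi^*$.

Let $\tau_1$ be the two-point function with all couplings equal to $K$. By (1), $\sum_{w\in B}\tau_1(z,w)\chi(w)\gtrsim L^2\bar\chi$. By Lemma 1(a),
$$\sum_{w\in B}(\tau_1-\tau)(z,w)\lesssim\sum_{\tilde u}g(z-\tilde u)\sum_{w\in B}g(\tilde u-w)\lesssim L^2\sum_{u\in S}g(z-u).$$
Here $\tilde u$ runs over all lifts of $S$. The nearest lift of $u$ contributes $O(L^2g(z-u))$. The others contribute $O(L^{4-d}\sum_{j\in\mathbb Z^d\setminus0}|j|^{4-2d})$, which is also $O(L^2g(z-u))$ because $d>4$. Thus $X\gtrsim L^2\chi^*$ for small $\delta_0$, proving (13).

Choose $R$ large and then $\delta$ small. By (11) and (13), Lemma 7 applies at every $u\in S$. By periodicity,
$$\frac{d\bar\chi_\lambda}{d\lambda}=\frac KV\sum_{u\in S}\sum_{x,y\in\mathbb Z^d}\frac{\partial\tau(x,y)}{\partial J_{e(u)}}\gtrsim\frac{|S|}V\bar\chi_\lambda^2 .$$
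Integration gives $\bar\chi_{1/2}\lesssim V/|S|\lesssim VQ/\mu(U)$. ∎

We next find weights $\mu$ for actual clusters. Let $G$ be the massive Green function on $\mathbb T$, with $\hat G(p)=(\epsilon(p)+L^{-2})^{-1}$. The standard random-walk lower bound gives $G\gtrsim g$. The function $f_x=G(x-\cdot)-L^2/V$ has sum zero. Gaussian domination allows us to use (2) for $f_x$ with
$$v\lesssim\frac1V\sum_{p\ne0}\epsilon(p)^{-3}\lesssim\nabla:=\begin{cases}L,&d=5,\\ \ln L,&d=6,\\1,&d\ge7.\end{cases}$$
This sum is where dimension six enters. With $\Phi=A\sqrt{\nabla\ell}$, w.h.p.
$$\sum_\Gamma f_x(\Gamma)^2\le\Phi^2\qquad\text{for every }x\in\mathbb T. \tag{14}$$

On this event, take any nonempty family of clusters, with union $U$ and sum of squared sizes $W^2$. Give each vertex of a member $\Gamma$ the weight $\mu=|\Gamma|/W$. Then $\mu\le1$ and $\mu(U)=W$. By Cauchy-Schwarz,
$$\sum_y g(x-y)\mu(y)\lesssim\Phi+L^2W/V. \tag{15}$$
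Proposition 8 now gives, simultaneously for all such families,
$$v(\mathbb T\setminus U)\lesssim L^{d+2}+V^2\Phi/W. \tag{16}$$
In every dimension, $L^{d+2}\le s_*^2$ and $V^2\Phi\lesssim s_*^3\ell$.

*Proof of Theorem 2(a).* Reveal whole clusters in a fixed vertex order. Stop when their squared sizes sum to at least $s_*^2\ell$, or when no vertex remains. By (16), the remainder $\Lambda$ has $v(\Lambda)\lesssim s_*^2\ell^{1/2}$ w.h.p.

Given the revealed clusters, $\Lambda$ carries the free FK measure. By (2), w.h.p. its squared cluster sizes sum to $O(s_*^2\ell^{3/2})$, and its total spin is $O(s_*\ell^{3/4})$.

The revealed clusters other than the last have squared sizes summing to less than $s_*^2\ell$. By Hoeffding's inequality, their signed sum is $O(s_*\ell)$ w.h.p.

All clusters except the last revealed one therefore have squared sizes summing to $O(s_*^2\ell^{3/2})$. Both $|M|$ and $\mathcal C_1$ lie within $O(s_*\ell)$ of the size of that last cluster. ∎

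### C. The probability of the vanishing sector

For $s\ge As_*\ell$ with $A$ large, Theorem 2(a) gives
$$\mathbb P(|M|\le s/2)-O(V^{-10})\le\mathbb P(\mathcal C_1\le s)\le\mathbb P(|M|\le2s)+O(V^{-10}).$$
Since $s_*\gg L^3$, Proposition 5 yields
$$\mathbb P(\mathcal C_1\le s)\asymp s/m\qquad(As_*\ell\le s\le m). \tag{17}$$
At $K_c$ we have $m\asymp V^{3/4}$ by (4). This proves the first assertion of Theorem 1.

### D. Cluster sizes within the sector

To show that the linear law stops near $s_*$, we first prove that small clusters carry little of the susceptibility. On $\mathbb Z^d$ with $d\ge6$, related volume bounds appear in [6].

**Lemma 9.** Consider either graph of Lemma 7, with all couplings equal to $K$. Let $1\le Q\le s$, and on $\mathbb T$ assume $s\le V^{2/3}/\ell$. Let $\mathcal B$ be the event that $\sum_{y\in\Gamma_0}g(x-y)>Q$ for some $x\in\Gamma_0$. Then
$$\mathbb E\min(|\Gamma_0|,s)\lesssim\sqrt{Qs}+s\,\mathbb P(\mathcal B).$$

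*Proof.* Let $D(U)$ be the decrease of $\sum_{x,y}\tau(x,y)$ caused by deleting a finite set $U$. Suppose $|U|\le s+1$ and $\sum_{y\in U}g(x-y)\le Q$ on $U$. Lemma 6 gives a sparse $S\subset U$ with $|S|\gtrsim|U|/Q$.

For the couplings $J_\lambda$, Lemma 1(a) and (11) give $\chi(u\pm Re_1)\ge\chi/2$ for $u\in S$. Here $R$ is large, $\delta$ is small, and we use $|S|\varepsilon_L=o(1)$. Integrating Lemma 7 over $\lambda$ gives
$$D(U)\gtrsim\chi^2|U|/Q. \tag{18}$$

Explore $\Gamma_0$ until it is finished, or $|\Gamma'|\ge s$, or $Y\ge H:=\chi\sqrt{s/Q}$. At this time $\mathbb EY=\chi$ and $Y\le2H$.

Let $p_x$ be the conditional probability that $x\in\Gamma_0$. By GHS, the conditional two-point function is at most $p_xp_y$ plus the two-point function with $\Gamma'$ deleted. Taking expectations and summing over $x,y$ gives
$$\mathbb ED(\Gamma')\le\mathbb EY^2\le2H\chi .$$
By (18), $\mathbb E|\Gamma'|\lesssim QH/\chi+s\,\mathbb P(\mathcal B)$. Finally,
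$$\min(|\Gamma_0|,s)\le|\Gamma'|+s\mathbf 1_{Y\ge H},\qquad \mathbb P(Y\ge H)\le\chi/H .$$
Inserting the value of $H$ proves the lemma. ∎

**Proposition 10.** If $0\le t\le t_*\ell^3$, then w.h.p. the clusters of size at least $s_*\ell^{-52}$ have total volume at least $s_*\ell^2$.

*Proof.* The event is increasing, so it suffices to prove it at one value $t\ge t_*\ell^3$.

*Case $d\ge6$.* Take $t=V^{-1/3}\ell^3$, so that $\chi\asymp V^{1/3}\ell^{-3}$. By (6), w.h.p. every cluster has size at most $b=A\chi^2\ell$. Apply (15) to single clusters. It shows that $\mathbb P(\mathcal B)=O(V^{-10})$ for some $Q\asymp\ell$. With $s=\chi^2\ell^{-2}\asymp s_*\ell^{-8}$, Lemma 9 gives $\mathbb E\min(|\Gamma_0|,s)\le\chi/20$.

Reveal clusters until their total volume exceeds $cV/\chi$. Before that time, (5) gives $v(\Lambda)\ge V\chi/2$. We can therefore always start from a vertex whose conditional mean cluster size is at least $\chi/2$.

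For the next cluster, put
$$X^-=|\Gamma|\mathbf 1_{|\Gamma|\le s},\qquad X^+=|\Gamma|\mathbf 1_{s<|\Gamma|\le b}.$$
The free measure on $\Lambda$ is dominated by the torus measure, so conditionally $\mathbb EX^-\le\chi/20$. By (6), it follows that $\mathbb EX^+\ge2\chi/5$. Hence
$$\mathbb E\,e^{(X^--X^+)/b}\le1+\frac{2\,\mathbb EX^--\frac12\mathbb EX^+}{b}\le1 .$$
The product of these exponentials is a supermartingale, so w.h.p. $\sum X^-\le\sum X^++10b\ell$. The total revealed volume is $\gtrsim s_*\ell^3$, while $b\ell\asymp s_*\ell^{-4}$. Thus $\sum X^+\gtrsim s_*\ell^3$ w.h.p.

*Case $d=5$.* Put $a=L\ell^{-12}$, $t=a^{-2}\ell^4$ and $B_a=[-a,a]^5$. We first work on $\mathbb Z^5$, where $\chi\asymp a^2\ell^{-4}$. By (1), $\Gamma_0\subset B_a$ except with probability $O(e^{-c\ell^2})$.

For $x\in B_a$ and $f=g(x-\cdot)\mathbf 1_{B_a}$, the variance of $\sum f\sigma$ is $O(a)$. By (2), we may take $Q=A\sqrt{a\ell}$ with $\mathbb P(\mathcal B)=O(V^{-10})$. For $s=a^{7/2}\ell^{-10}=s_*\ell^{-52}$, we have $\sqrt{Qs}=o(\chi)$. Lemma 9 and (6) give
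$$\mathbb E\big[|\Gamma_0|;\ |\Gamma_0|>s,\ \Gamma_0\subset B_a\big]\ge\chi/2 .$$

Let $X$ be the sum of $|\Gamma|^2$ over clusters contained in $B_{2a}$ and larger than $s$. Summing the last bound over starting points in $B_a$ gives $\mathbb EX\gtrsim a^7\ell^{-4}$. By (2) with $f=\mathbf 1_{B_{2a}}$, we have $X\lesssim a^7\ell$ w.h.p. Also $X\le V^2$ always. Therefore $\mathbb P(X>0)\gtrsim\ell^{-5}$.

Condition on all clusters that meet the complement of $B_{2a}$. What remains is a free measure on a subset of $B_{2a}$. The free measure on the whole box thus has a cluster larger than $s$ with probability $\gtrsim\ell^{-5}$.

The torus measure dominates independent free measures on $\asymp\ell^{60}$ disjoint copies of this box. W.h.p., $\gtrsim\ell^{55}$ of them contain such a cluster. These clusters have total volume $\gtrsim\ell^{55}s=s_*\ell^3$. ∎

Proposition 10 gives $\mathcal C_1\ge s_*\ell^{-52}$ w.h.p. Within $\mathcal S$, one cluster cannot account for a volume $s_*\ell^2$. Hence
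$$\mathbb P(\mathcal S,\ \mathcal C_2<s_*\ell^{-52})=O(V^{-10}). \tag{19}$$
Since $\mathbb P(\mathcal S)\asymp s_*\ell V^{-3/4}$ is much larger than this error, Theorem 1 follows.

### E. The mean size of the second-largest cluster

*Proof of Theorem 2(b).* The lower bound follows by restricting the expectation to $\mathcal S$ and using (19).

For the upper bound let $d\ge7$, so that $\Phi\asymp\ell^{1/2}$. By (16) and Lemma 2, w.h.p. deleting any one cluster $\Gamma$ leaves a graph with
$$\chi^*\lesssim L^2+V\ell^{1/2}/|\Gamma|.$$
Condition on a given set with this property being a cluster, and apply (6) in its complement. There are at most $V$ clusters, so summing over such sets gives, w.h.p.,
$$\mathcal C_2\lesssim L^4\ell+V^2\ell^2/\mathcal C_1^2 .$$
Also $\mathcal C_2\le\mathcal C_1$. Put $a_j=2^jAs_*\ell$. Theorem 1 gives
$$\mathbb E\,\mathcal C_2\lesssim L^4\ell+\frac{a_0^2}{V^{3/4}}+\sum_{j\ge0}\frac{V^2\ell^2}{a_j^2}\,\frac{a_{j+1}}{V^{3/4}}\lesssim V^{7/12}\ell^2 .$$
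The last step uses $4<7d/12$. ∎

## IV. Results near criticality

*Proof of Theorem 3.* Part (a) is (17), whose derivation was uniform in $K$.

In part (b), (4) gives $m\asymp\sqrt{V/t}\gg s_*\ell$. By Theorem 2(a), $\mathbb P(\mathcal C_1\le s)$ lies between the probabilities $\mathbb P(|M|\le s\pm As_*\ell)$, up to $O(V^{-10})$. For $s_*\ell\ll s\lesssim m$, (8) and (9) show that both are $(1+o(1))\mathbb P(m|Z|\le s)$. Monotonicity in $s$ extends this to larger $s$.

In part (c), (4) gives $m\asymp s_*$. By (2), $\mathcal C_1\lesssim s_*\ell^{1/2}$ w.h.p. Proposition 10 then forces at least two clusters of size at least $s_*\ell^{-52}$. ∎

In particular, take $t=L^{-\lambda}$ with $\max(2,d/3)<\lambda<d/2$. The largest cluster then has size of order $L^{(d+\lambda)/2}$, as predicted in [1]. Its limiting law is half-normal, and $\mathcal C_2/\mathcal C_1\to0$ in probability.

## V. Discussion

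The two upper critical dimensions enter through different sums. The bubble sum $V^{-1}\sum_{p\ne0}\epsilon(p)^{-2}$ is bounded above four dimensions, where the law of $M$ has order $V^{-3/4}$ per unit length near zero. The triangle sum $V^{-1}\sum_{p\ne0}\epsilon(p)^{-3}$ changes behavior at six, and fixes the scale $s_*$ down to which $|M|$ is the size of one cluster. The probability of the sector is the ratio of these two scales, $s_*/V^{3/4}$, up to logarithms.

Several questions remain open. We have not removed the logarithms at the scale $s_*$, and the power $52$ is not optimized. The limiting cluster law within the sector is not identified. For $d=5,6$ we prove only the lower bound on $\mathbb E\,\mathcal C_2$. Even $L$ is assumed in order to use Gaussian domination. The conjectures of [1] on unwrapped radii and spanning clusters are not addressed.
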